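\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\TT}{\mathrm{T}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newdefinition{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\begin{frontmatter}
\title{Finite-Time Singularities of the Equations for Viscoelastic Fluids\\ in a Class of H\"older Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an incompressible viscous fluid with Hookean elasticity can develop a singularity in finite time. The domain is periodic, of dimension two or three. There is no external force, and the density, viscosity and elasticity coefficient are arbitrary positive numbers. For some $\alpha>0$ the initial velocity is $C^{1,\alpha}$ and the initial deformation tensor is the Jacobi matrix of a volume-preserving $C^{1,\alpha}$ diffeomorphism, so all the physical constraints hold. The solution is unique up to the time at which the deformation becomes unbounded. In two dimensions the singularity is caused by the elasticity, since the Navier--Stokes equations are globally regular there. We also show that smooth solutions admit no a priori bound in terms of these H\"older norms. The problem for $C^\infty$ data is left open.
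\end{abstract}
\begin{keyword}
Incompressible viscoelastic flows; finite-time blow-up; H\"older solutions; laminates.
\end{keyword}
\end{frontmatter}

\section{Introduction}

An incompressible fluid with Newtonian viscosity and Hookean elasticity obeys
\begin{equation}\label{1.1}
\begin{cases}
\rho v_t+\rho v\cdot\nabla v+\nabla p-\mu\Delta v=\kappa\div(UU^{\TT}),\\
U_t+v\cdot\nabla U=\nabla v\,U,\\
\div v=0.
\end{cases}
\end{equation}
Here $v$, $p$ and $U$ are the velocity, the pressure and the deformation tensor, and $\rho,\mu,\kappa$ are positive constants. In a physical motion $U$ comes from a volume-preserving flow map $\zeta$:
\begin{equation}\label{1.2}
U=\nabla\zeta\circ\zeta^{-1},\qquad \det\nabla\zeta=1 .
\end{equation}
Hence $\det U=1$, $\div U^{\TT}=0$, and the columns of $U$ commute. Much of the theory of \eqref{1.1} rests on these identities.

Global strong solutions near the rest state were obtained in \cite{LLZ,CZ,LeiLZ,LZ}, and global weak solutions near it in \cite{HL}. Jiang and Jiang \cite{JJ} showed that the initial velocity may be large if $\kappa$ is large enough. Other large velocities are allowed in \cite{WXYY}. Local existence and uniqueness in H\"older spaces, for models of this type, are due to Constantin \cite{Con}; see also \cite{CL}. Blow-up criteria can be found in \cite{CM,FZZ,WXYY}. In particular, in two dimensions a smooth solution continues as long as $U$ stays bounded. With stress diffusion the two-dimensional Oldroyd-B model is globally regular \cite{CK}. Without it, computations show rapid growth of the stress at hyperbolic points \cite{TS}. Whether large solutions of \eqref{1.1} are global is stated as an open problem in \cite{HLL,JJ,WXYY}, in two dimensions as well as in three.

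In this paper we give a negative answer in the H\"older class. For all $\rho,\mu,\kappa>0$ we construct a two-dimensional solution of \eqref{1.1}--\eqref{1.2} whose deformation tensor becomes unbounded in finite time. Thus elasticity, which prevents singularities in the regime of \cite{JJ}, can also create them in a fluid that would otherwise have none.

We use several ideas from elsewhere. Blow-up in H\"older classes driven by a nearly linear hyperbolic flow goes back to Elgindi \cite{El}. The leading-order formula for such a flow goes back to Kiselev and \v Sver\'ak \cite{KS}, and the use of separated regions at many scales to C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}. Inserting an oscillation into an exact solution and then correcting it is the pattern of the recent constructions \cite{OA,Zh,DY} for inviscid equations. Plane waves on linear flows \cite{CC}, their transient growth \cite{Orr}, and sequential laminates \cite{FM} are classical. The new point is a mechanism that produces a strongly nonuniform stress from the nearly uniform one which \eqref{1.2} imposes at small scales.

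\subsection{Reformulation}

Write $\zeta(y,t)=y+\eta(y,t)$ with $\eta$ periodic, and put $u=\eta_t$, $F=\nabla\zeta$ and $A=F_tF^{-1}$. We keep the letter $p$ for the pressure in Lagrangian coordinates. By the Piola identity, \eqref{1.1}--\eqref{1.2} become
\begin{equation}\label{1.3}
\begin{cases}
\rho\zeta_{tt}=\div\mathcal P,\qquad \mathcal P:=\kappa F+\big(\mu(A+A^{\TT})-pI\big)F^{-\TT},\\
\det F=1,\\
(\eta,u)|_{t=0}=(\eta^0,u^0).
\end{cases}
\end{equation}
A \emph{H\"older solution} on $[0,T)$ is a family of diffeomorphisms with $\eta,u\in C^0([0,T),C^{1,\alpha})$ that satisfies \eqref{1.3} in distributions, with $p\in C^0([0,T),C^{\alpha})$.

\subsection{Main results}

We first fix some notation. The letter $C_0$ denotes absolute constants, which may change from line to line. We write $\nabla^\perp=(-\partial_2,\partial_1)$ and $\mathsf D_s=\diag(e^{-s},e^{s})$. The reflection $y_k\mapsto-y_k$ is $R_k$. The negative variation of a function $f(t)$ is $\int\max(-\dot f,0)\,dt$.

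\begin{thm}\label{thm1}
Let $\rho,\mu,\kappa>0$. There are $\alpha\in(0,1)$, $T_*\in(0,\infty)$ and $\eta^0,u^0\in C^{1,\alpha}(\mathbb T^2)\cap C^\infty(\mathbb T^2\setminus\{0\})$ such that \eqref{1.3} has a unique H\"older solution on $[0,T_*)$, and
$$\limsup_{t\to T_*}|\nabla\eta(0,t)|=\infty .$$
Moreover, there are smooth solutions $\eta_n$ of \eqref{1.3} on intervals $[0,t_n]\subset[0,T_*)$ whose initial data converge to $(\eta^0,u^0)$ in $C^{1,\alpha}$, and for which $|\nabla\eta_n(0,t_n)|\to\infty$.
\end{thm}

Let us describe the proof. A shear wave $I+b\,f\otimes k$ with $f\perp k$, placed on an affine flow $F(t)$, satisfies $\dot b=-b/|Ff|^2$ when inertia is neglected and $\mu=\kappa=|f|=|k|=1$. So small waves decay, and a small perturbation of the stress is not amplified by stretching alone. Three observations get around this.

\begin{enumerate}
\item[(1)] On scales larger than its wavelength, a shear wave acts as an extra family of elastic fibres. Suppose that their density varies in a direction almost parallel to them. Then they bend when they are most stretched. If the flow now \emph{reverses}, the bent parts are stretched in turn, and they become much stronger fibres perpendicular to the old ones.
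\item[(2)] Fibres placed in $O(\log\Omega)$ nested regions drive a hyperbolic flow at the origin. They can accelerate it from the rate $\Omega$ to the rate $\Omega^q$ and then reverse it.
\item[(3)] Each generation uses the two preceding reversals. The first turns a wave whose amplitude is a negative power of $\Omega$ into strong fibres. The second bends these fibres in a prescribed pattern. All lengths and all stability constants of a generation are powers of $\Omega$, and this gives H\"older data.
\end{enumerate}

The induction is carried out in Section \ref{sec2}. It relies on Proposition \ref{pro}, which is proved in Sections \ref{sec3} and \ref{sec4}.

Returning to Eulerian coordinates, and taking the solution independent of $x_3$ in three dimensions, we obtain the following statement.

\begin{thm}\label{thm2}
Let $\rho,\mu,\kappa>0$ and $n\in\{2,3\}$. For some $\alpha>0$ there are data $(v^0,U^0)\in C^{1,\alpha}\times C^\alpha(\mathbb T^n)$, with $\div v^0=0$ and $U^0$ of the form \eqref{1.2}, for which \eqref{1.1} has a unique solution in $C^0([0,T_*),C^{1,\alpha}\times C^\alpha)$, where $T_*<\infty$ and $\limsup_{t\to T_*}\|U(t)\|_{L^\infty}=\infty$.
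\end{thm}

\begin{rem}
The exponent $\alpha$ is small, and the data are large and depend on $\kappa$. We do not show that $U^0\in H^2$, so the question of global regularity remains open for $H^2$ and for $C^\infty$ data. However, by the last assertion of Theorem \ref{thm1}, it cannot be settled by bounding $U$ in terms of the time and the $C^{1,\alpha}\times C^\alpha$ norm of the data.
\end{rem}

\section{Proof of Theorem \ref{thm1}}\label{sec2}

We rescale time by $\mu/\kappa$ and length by $\mu/\sqrt{\rho\kappa}$. Then $\rho=\mu=\kappa=1$, and the side of the torus is some fixed number. All time intervals lie in $[0,1]$.

A solution is \emph{symmetric} if it commutes with $R_1$ and $R_2$. In that case $F(0,t)=\diag(e^{\Lambda(t)},e^{-\Lambda(t)})$, and we call $\Lambda$ its \emph{path}. We always have $\Lambda(0)=0$. A smooth solution has \emph{size} $(\mathcal K,\mathfrak m)$ if $\mathfrak m(t)$ is nondecreasing and
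$$1+|A|+|F|^2+|p|\le\mathfrak m(t)\le\mathcal K,\qquad \|(v,U)(t)\|_{H^{10}}\le\mathcal K .$$
We fix large absolute constants $C_1$ and then $q$, and define $c$ and $h$ by
$$c=\frac3{q(q-1)},\qquad e^{2h}=2^{1+4c}.$$

\subsection{Paths and cascades}

Let $\Lambda$ be a path on $[0,T]$. Let $\Omega\ge2$, $L\ge0$, $J>0$ and $0\le t_-\le t_+<T$. Put $d_b=L-\Lambda$. For $t\le t_+$ let $D(t)$ be the variation of $\Lambda$ on $[t,t_+]$, and put $D=0$ afterwards. The path is \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item[(A1)] $d_b\ge-1$, $d_b(t_+)\le1$, $D(0)\le L+\frac5q\log\Omega$, and $\int_0^{t_+}e^{2|\Lambda|}dt+e^{2L}/\Omega\le J$.
\item[(A2)] On $[t_-,t_+]$ we have $D\le d_b+C_1$ and $t_+-t\le C_1\Omega^{-1}2^{d_b/h}$. Either $t_+=L=0$, or $L\ge\frac13\log\Omega$ and $d_b(t_-)\ge L-1$.
\item[(A3)] On $[t_+,T]$ the negative variation of $d_b$ is at most $C_1$, and $t-t_+\le C_1(2+d_b)/\Omega$. Also $\int_{t_+}^Te^{-6d_b}dt\ge1/(C_1\Omega)$.
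\item[(A4)] If $t_->0$, put $\ell=\exp(-\min_{[0,t_+]}\Lambda)$. Then
$$\sqrt\Omega\,e^{-L}\le\Omega^{-1/q^2}\min\Big\{\ell^2,\ \ell^{-2}\int_0^{t_-}e^{-6\Lambda}dt\Big\},$$
and $-\Lambda(s)\le\max\{\frac12\log\ell,\,C_1-\Lambda(t)\}$ for $s\le t\le t_-$.
\end{enumerate}
The times $t_-$ and $t_+$ are the last two reversals, and $\Omega$ is the rate at $t_+$.

Let $g$ be smooth, with $0\le g\le1$, $g=0$ on $(-\infty,0]$ and $g=1$ on $[w_0,\infty)$. Let $M\ge10$. A \emph{program} consists of positive integers $N,I$ and numbers $\lambda$, $\lambda_i$, $d_i$ ($N\le i<N+I$) with
$$\Omega^{1-1/q}\le\lambda\le\Omega,\quad N+I\le2q\log\Omega,\quad|\lambda_i|\le M\lambda2^i,\quad|d_i-hi|\le M .$$
For $z$ in the \emph{block} $[i,i+1)$ put $\mathcal G(z,d)=\lambda_ig(d-d_i)$, and put $\mathcal G=0$ outside the blocks.

Consider a function $d(z,t)$ of $z\in[-\infty,\infty]$ and $t\ge t_+$, of class $C^1$ in $t$, with $d(-\infty,\cdot)=d_b$. It will be the logarithm of the stretch along $e_2$ at a distance from the origin that decreases as the \emph{depth} $z$ increases. Define
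\begin{gather*}
n(t)=h^{-1}\max\Big\{0,\max_{t_+\le s\le t}d(\infty,s)\Big\},\qquad\bar z=\max(z,N),\\
\Theta=\min(\bar z,n),\qquad\Xi=\bar z-\Theta,\qquad W(z,t)=\lambda\,2^{z}\,2^{-(1+3c)\Xi}.
\end{gather*}
We call $d$ a \emph{cascade} with accuracy $\varepsilon$ if $|d(z,t_+)-d_b(t_+)|\le\varepsilon$ and, for $z'<z$,
\begin{equation}\label{casc}
\Big|d_t(z,t)-d_t(z',t)-\int_{z'}^z\mathcal G(s,d(s,t))\,ds\Big|\le\varepsilon\sup_{z'\le s\le z}W(s,t).
\end{equation}
We shall use the following a priori bounds, for $t_+\le s\le t$ and all $z$:
\begin{enumerate}
\item[(B1)] $t-s\le M\lambda^{-1}2^{-n(s)}$;
\item[(B2)] $|d(z,t)-h\Theta(z,t)|\le M$ and $n(t)\le N+I+M$;
\item[(B3)] the negative variation of $d(z,\cdot)$ on $[t_+,t]$ is at most $M$;
\item[(B4)] $\int_{t_+}^t\sup_z|d_t|\,ds\le M\log\Omega$.
\end{enumerate}

\begin{pro}\label{pro}
Given $M,\varepsilon,g$, there are $N_0,J_0,\Omega_0$ with the following property. Let $\zeta$ be a symmetric smooth solution on $[0,T]$, of size $(\mathcal K,\mathfrak m)$, with $|\zeta_t|\le V$. Suppose that its path is admissible with $\Omega\ge\Omega_0$ and $J\le J_0$. Take any program with $N\ge N_0$.

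Then there is a cascade with accuracy $\varepsilon$ that satisfies {\rm(B1)--(B4)} on an interval $[t_+,T^\sharp]$. Either $T^\sharp=T$, or equality is reached in one of these bounds at $T^\sharp$. For each $T'\in(t_+,T^\sharp]$ there is a symmetric smooth solution $\zeta'$ on $[0,T']$, with path $\Lambda'$ and size $(\mathcal K',\mathfrak m')$, such that:
\begin{enumerate}
\item[(1)] $L-\Lambda'-d(\infty,\cdot)$ and its derivative are at most $\Omega^{-1}$ in modulus on $[t_+,T']$. The variation of $\Lambda'-\Lambda$ is at most $2^{-cN}$ on $[0,t_+]$ and at most $\Omega^{-1/2}$ on $[0,t_-]$.
\item[(2)] $|\zeta'_t|\le V+\Omega^{-1}$, and
$$\int\mathfrak m'\le C_0\int\mathfrak m+C\log\Omega,\qquad\log\mathcal K'\le C_0\log\mathcal K+C\Big(\log\Omega+\int\mathfrak m\Big).$$
Here $C_0$ is independent of $q$, and $C$ depends only on $q,M,\varepsilon,g$, the torus and an upper bound for $V$.
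\item[(3)] The initial data of $\zeta'$ and $\zeta$ agree for $|y|\ge\Omega^{-1}$. Suppose that $t_->0$, that $|\Lambda|+|\dot\Lambda|\le B$ on $[0,t]$, and that $\Omega$ is large depending on $B$. Then $|F'-F|+|F'_t-F_t|\le C(B)\Omega^{-1/(2q^2)}$ on $[0,t]$.
\end{enumerate}
\end{pro}

We apply Proposition \ref{pro} to two programs. Both proofs use the following consequence of (B1), obtained by summing over the time intervals on which $z-n\in[k,k+1]$:
\begin{equation}\label{Wint}
\int_{t_+}^tW(z,s)\,ds\le C(q)M\qquad\text{if }z\ge\max(N,n(t)).
\end{equation}

\begin{lem}[Acceleration]\label{acc}
There are $M,\varepsilon,g,H_0$, depending only on $q$, with the following property. Let the path be admissible with $\Omega$ large, and suppose that on $[t_+,T]$
\begin{equation}\label{down}
\begin{gathered}
|\dot d_b|\le6\Omega,\qquad\Omega\le\dot d_b\le2\Omega\ \text{ where }d_b\ge1,\\
d_b\text{ has negative variation at most }1,\qquad d_b(T)=H:=hN+H_0 .
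\end{gathered}
\end{equation}
Take $\lambda=\Omega2^{-N}$, $I=\lfloor(q-1)\log_2\Omega\rfloor$, $\lambda_i=\lambda2^i$, $d_i=hi$, and put $N'=N+I+7$. Then the cascade reaches $d(\infty,\cdot)=hN'+3$ before $T^\sharp$. Once $d_b\ge1$ we have $d_t(\infty,\cdot)\ge\Omega/2$. Once $d(\infty,\cdot)\ge hN'-2$ we have $0.9\le d_t(\infty,\cdot)/(\Omega2^I)\le1.1$.
\end{lem}

\begin{proof}
Take $w_0=h/1000$, and let $\varepsilon$ be small depending on $M$. We work until $d(\infty,\cdot)=hN'+3$. Since $\mathcal G\ge0$, \eqref{casc} and \eqref{Wint} give $d(z,t)\le d(\infty,t)+w_0$ for $z\ge\max(N,n(t))$. Hence $\mathcal G$ vanishes on the blocks $j\ge i$ as long as $hn\le hi-w_0$. During this time
\begin{equation}\label{same}
|d(z,t)-d(\infty,t)|\le w_0\quad\text{for }z\ge i,\text{ and for all }z\text{ if }i=N .
\end{equation}
Since $\sup_{s\le z}W\le\lambda2^{\Theta(z,t)}$, we get $d_t\le10\lambda2^\Theta$ for $n\ge N-1$. Before that, $|d_t-\dot d_b|\le\varepsilon\Omega$.

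We claim that $g=1$ on the blocks $j\le n-2$. While this holds, the contributions of these blocks and of $\dot d_b$ add up geometrically. So $d_t\ge\max(\Omega/2,\lambda2^{\Theta-3})$ when $d_b\ge1$ and $n\le N+I+2$. In particular, blocks on which $g=1$ stay so. Now let $z$ lie in the block $i-1$. By \eqref{same}, $d(z,\cdot)\ge h(i-1)-2w_0$ when $n=i$. It takes a time at least $h/(10\lambda2^{i+1})$ for $n$ to go from $i$ to $i+1$. In this time $d(z,\cdot)$ gains at least $h/320\ge3w_0$. This proves the claim by induction.

For $n\ge N+I+1$ all blocks are active, and $d_t(\infty,\cdot)=\Omega2^I(1+O(\varepsilon))+O(\Omega)$. Altogether, $d_t$ is comparable to $\max(\Omega,\lambda2^\Theta)$ once $d_b\ge1$, with absolute constants. Together with \eqref{same}, this gives (B1)--(B4) with constants that depend only on $q$. We choose $M$ to be more than twice these constants. The time elapsed after $n=N$ is $O(1/\Omega)$, so $T$ is not reached if $H_0$ is large.
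\end{proof}

\begin{lem}[Reversal]\label{rev}
Let $M_0\ge1$, and let $H$ be large depending on $M_0$. There are $M,\varepsilon,g$ with the following property. Let the path be admissible, and put $\Sigma=\lambda2^N$. Suppose that on $[t_+,T]$ the function $d_b$ has negative variation at most $2$ and total variation at most $M_0\log\Omega$, that it reaches $hN+2$, and that
$$T-t\le M_0\lambda^{-1}2^{-d_b/h},\qquad\Sigma\le\dot d_b\le2\Sigma\ \text{ where }d_b\ge hN-1 .$$
Take $I=3$ and $Q=100H$, and let the three blocks have
$$(\lambda_i)=Q\Sigma\,(1,-\tfrac12,-\tfrac34),\qquad(d_i)=hN+(0,\,1+8H,\,1).$$
Then, before $T^\sharp$, the function $d(\infty,\cdot)$ rises to a maximum $hN+O(H)$ at a time $t'$ and then drops by $H+1$. Its negative variation on $[t_+,t']$ is at most $3$. With $\Omega'=20H\Sigma$ and $d'=d(\infty,t')-d(\infty,\cdot)$ we have
$$t'-t\le C_0\Omega'^{-1}2^{d'/h}\quad\text{on }[t_+,t'].$$
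Where $d'\le H+1$ we have $|\dot d'|\le5.5\Omega'$. After $t'$ we have $1.1\Omega'\le\dot d'\le1.3\Omega'$, except on an initial interval of length at most $1/(100\Omega')$.
\end{lem}

\begin{proof}
First let $\varepsilon=0$ and replace $g$ by the Heaviside function. Then $d=d_b$ until $d_b=hN$. After that, the rate at the inner end of the first block is $\dot d_b+Q\Sigma$. The second block reduces this rate to $\dot d_b+Q\Sigma/2$ once the value $hN+1+8H$ is reached. The third block subtracts $3Q\Sigma/4$ once the value $hN+1$ is reached.

Thus $d(\infty,\cdot)$ has successively the rates $\dot d_b+Q\Sigma$, $\dot d_b+Q\Sigma/4$ and $\dot d_b-Q\Sigma/4$. In the middle stage it rises by an amount between $2H$ and $3H$. So the third block stays above its threshold while $d(\infty,\cdot)$ drops by $H+1$. All this takes a time less than $0.2/\Sigma$, during which $d_b\le hN+1$.

Before $d_b=hN$ we have $d'\ge2H+hN-d_b$. The time remaining until $d_b=hN$ is therefore at most
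$$M_0\Sigma^{-1}2^{N-d_b/h}\le20HM_0\,2^{-2H/h}\,\Omega'^{-1}2^{d'/h}.$$
This is at most $\Omega'^{-1}2^{d'/h}$ for large $H$. All the assertions follow in this limiting case, as do (B1)--(B4) with constants that depend only on $q,H,M_0$. We fix $M$ larger than twice these constants.

Every threshold is crossed once, at a speed at least $\Sigma$. For the actual cascade, each crossing therefore lasts $O(w_0/\Sigma)$. By (B2) and \eqref{Wint}, the errors in \eqref{casc} are $O(\varepsilon\Sigma)$ and have integral $O(\varepsilon)$. Going through the three blocks in order, we see that $d$ differs from the limiting case by $O(w_0+\varepsilon)$. The rates differ by $O(\varepsilon\Sigma)$ outside three time intervals of length $O((w_0+\varepsilon)/\Sigma)$. The constants depend only on $q,H,M$, so it suffices to take $w_0$ and $\varepsilon$ small.
\end{proof}

\subsection{The induction}

We choose the constants of Lemma \ref{acc}, and then $N=N_0$ from Proposition \ref{pro}, increased if necessary. This fixes $H$. We then choose the constants of Lemma \ref{rev}, and finally a large $\Omega_1$. In this subsection $O(1)$ and $\asymp$ may depend on $H$ but not on $n$ or $\Omega_1$.

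We construct symmetric smooth solutions $\zeta_n$ on $[0,T_n]$, numbers $\Omega_n,L_n$, and times $0=t_0=t_1<t_2<\dots<t_n<T_n$. The requirement is that, after exchanging the axes when $n$ is even, the path of $\zeta_n$ is admissible with $(\Omega,L,t_-,t_+)=(\Omega_n,L_n,t_{n-1},t_n)$ and satisfies \eqref{down}.

Let $v_*$ be the steady cellular Euler flow on the torus with $\nabla v_*(0)=\diag(-1,1)$. Let $\zeta_1$ have the data $\eta^0=0$, $u^0=\frac32\Omega_1v_*$. In the time variable $\Omega_1t$, the pair $(v,U)/\Omega_1$ solves \eqref{1.1} with viscosity $1/\Omega_1$, and its initial stress is $\Omega_1^{-2}I$. By the usual $H^k$ energy estimate, $v/\Omega_1\to\frac32v_*$ in $C^1$ on bounded intervals of the new time as $\Omega_1\to\infty$. So the requirement holds for $n=1$, with $L_1=0$.

Given $\zeta_n$, apply Proposition \ref{pro} with the program of Lemma \ref{acc}. The resulting path is admissible with the same $\Omega,L,t_\pm$, because the verifications below tolerate a change of $\Lambda$ of variation at most $1$. It satisfies the hypotheses of Lemma \ref{rev}, with $N'$ in place of $N$, with $\Sigma=\frac34\Omega_n2^{I}$, and with $M_0$ depending only on $q$. Apply Proposition \ref{pro} again with the program of Lemma \ref{rev}. We obtain $\zeta_{n+1}$. Let $t_{n+1}$ be the time of the new extremum and $L_{n+1}$ the value of $|\Lambda|$ there. We stop at the time $T_{n+1}$ when the drop equals $H$. Then
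$$\Omega_{n+1}=15H\,\Omega_n2^{I}\asymp\Omega_n^q,\qquad L_n+L_{n+1}=hI+O(1).$$
Lemma \ref{rev} gives \eqref{down}, (A3) and the first part of (A2), with an absolute $C_1$.

Put $m_n=\Omega_ne^{-2L_n}$. Since $2^{4cI}\asymp\Omega_n^{12/q}$, we have
$$m_1=\Omega_1,\qquad m_{n+1}\asymp\Omega_n^{2-12/q}/m_n .$$
By induction $\Omega_n^{1/2}\le m_{n+1}\le\Omega_n^2$. Hence $m_n\le\Omega_n^{2/q}$ and $\frac13\log\Omega_n\le L_n\le\frac12\log\Omega_n$ for $n\ge2$.

By part (1) of Proposition \ref{pro}, all later steps together change the path on $[0,t_k]$ by a function of variation at most $1$. Therefore
$$D(0)\le L_n+2\sum_{k<n}L_k+O(n),\qquad\int_0^{t_n}e^{2|\Lambda|}dt\le O(1)\sum_{k\le n}m_k^{-1}.$$
This gives (A1), with $J$ as small as we like, and the rest of (A2).

Condition (A4) concerns $\zeta_{n+1}$ for $n\ge2$. Here $\ell^2\asymp\Omega_n/m_n$. Near $t_n$ the rate is $O(\Omega_n)$, so $\int_0^{t_n}e^{-6\Lambda}dt$ is at least a constant times $\ell^6/\Omega_n$. It follows that
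$$\frac{\sqrt{m_{n+1}}}{\min\{\ell^2,\ \ell^{-2}\int_0^{t_n} e^{-6\Lambda}dt\}}\le O(1)\,m_n^{3/2}\Omega_n^{-6/q}\le O(1)\,\Omega_n^{-3/q}\le\Omega_{n+1}^{-1/q^2}.$$
The last condition in (A4) holds because $|\Lambda|\le L_{n-1}+O(1)\le\frac12\log\ell$ before $t_{n-1}$, and $\Lambda$ decreases on $[t_{n-1},t_n]$ up to a bounded variation. This completes the induction.

We take $q>2C_0^2$, with $C_0$ as in part (2) of Proposition \ref{pro}. Then part (2) gives first $\int\mathfrak m_n\le C\log\Omega_n$ and then $\mathcal K_n\le\Omega_n^C$, with $C$ independent of $n$. The times $t_n$ increase to some $T_*>0$, and the $T_n$ decrease to $T_*$.

Fix $t<T_*$. By part (3) and induction, $|\Lambda_n|+|\dot\Lambda_n|$ is bounded on $[0,t]$ uniformly in $n$. Moreover, for large $n$,
$$|F_{n+1}-F_n|+|\partial_t(F_{n+1}-F_n)|\le C(t)\,\Omega_n^{-1/(2q^2)}\quad\text{on }[0,t].$$
The Lipschitz norms of these differences are at most $\Omega_n^C$. By interpolation, $(\eta_n,u_n)$ converges in $C^0([0,t],C^{1,\alpha})$ for some $\alpha>0$ that does not depend on $t$. After decreasing $\alpha$, the Eulerian fields converge too, and so do the pressures, by Schauder estimates. The limit is a H\"older solution, and $|\Lambda(t_n)|\ge L_n-1\to\infty$. By part (3), its data are smooth away from the origin. Uniqueness follows from Lemma \ref{stab} below. This proves Theorems \ref{thm1} and \ref{thm2}. \hfill$\Box$

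\section{The homogenized problem}\label{sec3}

In this section and the next we assume the hypotheses of Proposition \ref{pro}. We write $F_b=\diag(e^\Lambda,e^{-\Lambda})$ and $A_b=\dot F_bF_b^{-1}$.

We choose parameters in this order: a small exponent $\beta$; two profiles $\alpha_\pm$ and a ratio $\varpi$; a large $K$; a small $\epsilon$ with $1/\epsilon\in\mathbb N$; and a small $\nu$. The constants $C_M$ depend only on $q$ and $M$. The constants $C$ may also depend on $g,\beta,\alpha_\pm,\varpi$, but not on $K,\epsilon,\nu$. The symbol $o(1)$ refers to the limit $J\to0$, $N\to\infty$, $\Omega\to\infty$ with all these parameters fixed.

Let $t_a$ be the first time at which $e^{d_b}=\Omega_a:=\Omega^{0.01}$, and let $t_b$ be the first time at which $e^{d_b}=\Omega^{0.0001}$. If $t_+=0$, put $t_a=t_b=0$. By (A1)--(A3) and $2^{1/h}<e^2$,
\begin{equation}\label{e2d}
t_-\le t_a\le t_b\le t_+,\qquad\int_{t_-}^Te^{-2d_b}dt\le C_M/\Omega .
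\end{equation}

\subsection{Laminates}

A laminate has levels $1\le i\le i_0$ and phases $\theta_i\in\mathbb R/\mathbb Z$. We write $\langle\cdot\rangle_i$ for the mean in $\theta_i$, $\langle\cdot\rangle$ for the total mean, and $\{f\}_i=f-\langle f\rangle_i$. Level $i$ has vectors $f_i\perp k_i$ of equal length, which may depend on the earlier phases. It has an amplitude $b_i(t,\theta_1,\dots,\theta_i)$ with $\langle b_i\rangle_i=0$.

Given $F_0(t)$ with determinant one and a time-independent matrix or vector $G$, put
$$F_i=F_{i-1}(I+b_if_i\otimes k_i),\qquad\tau_{i_0}=(F_{i_0}G)(F_{i_0}G)^{\TT},\qquad\tau_{i-1}=\langle\tau_i\rangle_i .$$
Let $\mathbf t_i$ and $\mathbf n_i$ be the unit vectors along $F_{i-1}f_i$ and $F_{i-1}^{-\TT}k_i$. These two vectors are orthogonal and have the same length. The laminate equations are
\begin{equation}\label{lam}
|F_{i-1}f_i|^2\,\dot b_i=\mathsf s_i:=-\{\mathbf t_i\cdot\tau_i\mathbf n_i\}_i .
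\end{equation}
If $\tau_i=F_iS^{(i)}F_i^{\TT}$, they read
\begin{equation}\label{lam2}
\dot b_i=-|F_{i-1}f_i|^{-4}\,\{F_{i-1}f_i\cdot F_iS^{(i)}k_i\}_i .
\end{equation}
The velocity gradients $A_i=\dot F_iF_i^{-1}$ satisfy $A_i=A_{i-1}+\mathsf s_i\,\mathbf t_i\otimes\mathbf n_i$.

Given $p_0$, put $p_i=p_{i-1}+\{\mathbf n_i\cdot\tau_i\mathbf n_i\}_i$ and
$$\Sigma_i=A_i+A_i^{\TT}+\tau_i-p_iI,\qquad\mathcal P_i=\Sigma_iF_i^{-\TT}.$$
Then $\Sigma_i\mathbf n_i=\Sigma_{i-1}\mathbf n_i$ and $\langle\Sigma_i\rangle_i=\Sigma_{i-1}$. Since $F_i^{-\TT}=F_{i-1}^{-\TT}(I-b_ik_i\otimes f_i)$, it follows that
\begin{equation}\label{piola}
\mathcal P_ik_i=\mathcal P_{i-1}k_i,\qquad\langle\mathcal P_i\rangle_i=\mathcal P_{i-1}.
\end{equation}

Let $\phi_i$ be the angle of $\mathbf t_i$. The \emph{state} $(\phi_1,\dots,\phi_{i_0},F_{i_0}G)$ solves a closed system driven by $A_0$:
\begin{equation}\label{state}
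\dot\phi_i=\mathbf t_i^\perp\cdot A_{i-1}\mathbf t_i,\qquad\partial_t(F_{i_0}G)=A_{i_0}F_{i_0}G .
\end{equation}
Its right-hand side is entire. With $m=\sup_\theta|F_{i_0}G|$, we measure a perturbation of the state by the largest of the quantities $\sup_\theta|\delta\phi_i|$ and $\sup_\theta|\delta(F_{i_0}G)|/m$. In this norm, real perturbations grow at a rate at most $C_0(|A_0|+m^2)$. We also need a sharper statement.

\begin{lem}\label{ana}
Take a solution of \eqref{state} on $[t_0,t]\subset[0,t_+]$ with $A_0=A_b$ and $\int m^2\le1$. Perturb $A_0$ by a complex trace-free matrix $E(s)$, and perturb the state at $t_0$ by a complex amount of size $\delta_0$. Put
$$\mathcal N=e^{2(D(t_0)-D(t))}\delta_0+\int_{t_0}^te^{2(D(s)-D(t))}|E(s)|\,ds .$$
If $\mathcal N\le1/C_0$, then the perturbed solution exists on $[t_0,t]$ and depends holomorphically on the perturbation. At time $s$ the perturbation has size at most $C_0\mathcal Ne^{-2(D(s)-D(t))}$.
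\end{lem}

\begin{proof}
The matrix $A_b$ contributes $-\dot\Lambda\sin2\phi_i$ to $\dot\phi_i$, and $|\dot m|\le(|\dot\Lambda|+C_0m^2)m$. So the size $\delta\le1$ of the perturbation satisfies
$$\dot\delta\le\big(2|\dot\Lambda|+C_0m^2+C_0|\dot\Lambda|\delta\big)\delta+C_0|E| .$$
Under the claimed bound, $\int|\dot\Lambda|\delta\le C_0\mathcal N$. Gronwall's inequality and a continuity argument give the result.
\end{proof}

\subsection{A laminate with five levels}

Put $s_i=\operatorname{sgn}\sin2\pi\theta_i$ and $\mathsf m_i=\mathsf m(\theta_i)$. Here $\mathsf m\not\equiv0$ is a fixed smooth odd periodic function with $|\mathsf m|\le1$ that vanishes near $0$ and $\frac12$. Put $\varsigma=s_1s_3\ell^{-2}$, with $\ell^{-2}:=0$ if $t_-=0$. Let $a$ be a small parameter and let $\chi\in[0,1]$. We take $G=I$ and
\begin{gather*}
k_1=k_5=e_1,\quad k_2=(1,s_1e^{-2L}a),\quad k_3=e_2,\quad k_4=(\varsigma,1),\\
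f_1=f_5=e_2,\quad f_2=(-s_1e^{-2L}a,1),\quad f_3=e_1,\quad f_4=(1,-\varsigma).
\end{gather*}
At $t=0$ all amplitudes vanish, except that
\begin{align*}
b_5&=\chi b_*\,\mathsf m_1^2\mathsf m_2^2\mathsf m_3\mathsf m_4^2\sin2\pi\theta_5&&\text{if }t_->0,\\
b_4&=\chi b_*\,\mathsf m_1\mathsf m_2^2\mathsf m_3^2\sin2\pi\theta_4&&\text{if }t_-=0.
\end{align*}
The system is invariant under conjugation by $R_1$ combined with a change of sign of $\theta_1,\theta_2,\theta_5$. It is also invariant under conjugation by $R_2$ combined with a change of sign of $\theta_3,\theta_4$ and $a$. The two conjugations coincide. Consequently, \emph{the mean stress $\tau_0$ is an even function of $a$} for every history $F_0$.

We call the solution with $a=0$ and $F_0=F_b$ the \emph{reference solution}. By symmetry its $\tau_2$ is diagonal, so $b_1=b_2=0$. Let $K_1,K_2$ be the rows of its matrix $F_b^{-1}F_5$ at time $t_a$. Put
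$$S(\theta_1,\theta_2)=e^{2L}\langle|K_1|^2\rangle_{3,4,5},\qquad\bar m^2=e^{2|\Lambda|}+\nu\Omega e^{-2d_b}\mathbf 1_{t\ge t_-}.$$
For $J\le\nu$ we have $\int_0^{t_+}\bar m^2\le C_M\nu$, by \eqref{e2d}.

\begin{lem}\label{ref}
One can choose $b_*$ so that the reference solution satisfies $m\le C_0\bar m$ on $[0,t_+]$ and
$$e^L|K_1|\le C_0\sqrt{\nu\Omega},\qquad|K_2|+\ell^{-2}|K_1|\le C_0 .$$
For $\chi=1$ we have $S=\nu\Omega(S_0+o(1))$, where $S_0$ is a positive constant times a product of positive even powers of $\mathsf m_1$ and $\mathsf m_2$. If $t_->0$, then $b_*^2\le C_0\Omega^{-1/q^2}$.
\end{lem}

\begin{proof}
If $t_-=0$, then $b_3=b_5=0$ and $\dot b_4=-e^{-2\Lambda}b_4$. We take $b_*=\sqrt{\nu\Omega}\,e^{-L}$ and use (A1).

Let $t_->0$. From \eqref{lam2} we get $\dot b_5=-b_5/|F_4e_2|^2$ and $S^{(4)}=I+B\,e_2\otimes e_2$, where $B=\langle b_5^2\rangle_5$. Moreover,
$$F_3f_4=\big(e^\Lambda(1-\varsigma b_3),\,-\varsigma e^{-\Lambda}\big),\qquad F_3e_2=(e^\Lambda b_3,\,e^{-\Lambda}),$$
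and $\ell^{-2}e^{-2\Lambda}\le1$. Let $y$ be the supremum of $|b_3|+|b_4|$ over the phases. As long as $\ell^{-2}y\le\frac12$, we have $|F_4e_2|\ge e^{-\Lambda}/2$, and \eqref{lam2} gives
$$\dot b_3=O(e^{-2\Lambda}y),\qquad\dot b_4=\varsigma e^{-2\Lambda}|F_3f_4|^{-4}\{B\}_4+O(e^{-2\Lambda}y).$$
Since $\int e^{2|\Lambda|}\le J$, we find $B=B(0)(1+O(J))$ and
$$b_3=O(Jb_*^2\mathcal I),\qquad b_4=s_1s_3\,\mathcal I\,\big(\{B(0)\}_4+O(Jb_*^2)\big),$$
where
$$\mathcal I(t)=\ell^{-2}\int_0^t\frac{e^{-2\Lambda}\,ds}{(e^{2\Lambda}+\ell^{-4}e^{-2\Lambda})^2}.$$
This integral is comparable to $\ell^{-2}\int_0^te^{-6\Lambda}ds$. Choose $b_*$ by $b_*^2\mathcal I(t_a)=\sqrt{\nu\Omega}\,e^{-L}$. We have $\mathcal I(t_+)\le2\mathcal I(t_a)$, because $\Lambda\ge0$ on $[t_a,t_+]$. By (A4), $b_*$ is as small as claimed and $\ell^{-2}y=o(1)$.

The rows of $F_b^{-1}F_5$ are $(0,b_4)+O(1+|b_3|+b_*|b_4|)$ and $O(1)$. This gives the assertions on $K_1$, $K_2$ and $S$, and the bound on $m$ for $t\ge t_-$. For $t\le t_-$, the last part of (A4) gives
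$$y\le C_0\ell^{-2}\max_{s\le t}e^{-4\Lambda(s)}\le C_0(1+e^{-2\Lambda(t)}),$$
so $m\le C_0e^{|\Lambda|}$.
\end{proof}

\subsection{The macroscopic equations}

Use the label $\xi=\mathsf D_{-L}y\in\mathbb R^2$, and take $\chi=1$ and $a=a(\xi)$. The \emph{homogenized problem} is
\begin{equation}\label{hom}
\begin{gathered}
v=A_bx+v',\qquad-\Delta v'+\nabla p'=\div(\tau-\tau_\infty),\qquad\div v'=0,\\
X_t=v(X,t),\qquad X|_{t=0}=y .
\end{gathered}
\end{equation}
Here $\tau$ is the mean stress of the five-level laminate with $F_0=\nabla_yX$, and $\tau_\infty(t)$ is that of the reference solution. We have $E:=\nabla v'=\mathcal T(\tau-\tau_\infty)$, where $\mathcal T$ is a singular integral operator with an even kernel. The kernel that takes $\tau_{22}$ to $E_{22}$ is
$$k_*(x)=\frac{\cos4\psi}{4\pi|x|^2},\qquad x=|x|(\cos\psi,\sin\psi).$$
Our function $a$ will be smooth, compactly supported, even in $\xi_1$ and odd in $\xi_2$. So $v$ commutes with $R_1$ and $R_2$.

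We shall compare the five-level laminate with a \emph{reduced laminate}. It has only the levels $1$ and $2$, it starts from $b_1=b_2=0$ at time $t_a$, and it is defined in the label $\xi$ by
$$F_0=\nabla_\xi X,\quad k_1=e_1,\quad f_1=e_2,\quad k_2=(1,s_1a),\quad f_2=(-s_1a,1),\quad G=\sqrt S\,e_1 .$$
Its mean stress $\tau^r$ is again even in $a$. Write
$$\nabla_\xi X=\begin{pmatrix}1&\vartheta\\0&1\end{pmatrix}\mathsf D_\sigma\begin{pmatrix}1&0\\\gamma&1\end{pmatrix},\qquad\varrho=e^{-2\sigma}.$$
With $A=\nabla v(X,t)$ we have
\begin{equation}\label{stg}
\dot\sigma=A_{22}+\vartheta A_{21},\qquad\dot\vartheta=A_{12}-2A_{22}\vartheta-A_{21}\vartheta^2,\qquad\dot\gamma=\varrho A_{21},
\end{equation}
and $(\sigma,\vartheta,\gamma)=(L,0,0)$ at $t=0$.

The basis $e^{-\sigma}e_1$, $e^\sigma(\vartheta,1)$ has the Gram form $e^{2\sigma}\mathsf Q$, where
$$\mathsf Q=\begin{pmatrix}\varrho^2&\varrho\vartheta\\\varrho\vartheta&1+\vartheta^2\end{pmatrix}.$$
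In this basis $F_1f_2$ and $F_2e_1$ have the coordinates
$$\mathsf a=(-s_1a,\ 1-s_1a(\gamma+b_1)),\qquad(\mathsf p,w)=(1,\gamma+b_1)+b_2\mathsf a .$$
So \eqref{lam2} becomes
\begin{equation}\label{red}
\dot b_2=-\varrho\,\frac{\{S\,\mathsf Q(\mathsf a,(\mathsf p,w))\}_2}{\mathsf Q(\mathsf a,\mathsf a)^2},\qquad
\dot b_1=-\varrho\,\frac{\{\langle S\mathsf p\,\mathsf Q((0,1),(\mathsf p,w))\rangle_2\}_1}{(1+\vartheta^2)^2}.
\end{equation}
For $\vartheta=\gamma=0$, the derivative of the solution in $a$ at $a=0$ satisfies
$$\dot b_2'=-\varrho\{S(w_1-s_1\varrho^2)\}_2,\qquad\dot b_1'=-\varrho\{\langle Sw_1\rangle_2\}_1,\qquad w_1=b_1'+b_2' .$$
By symmetry $\langle Sw_1\rangle=0$. Put $\mathsf c=\langle Sw_1^2\rangle$. It depends only on the history of $\varrho$. Let $\mathsf c_*$ be its value at time $T$ for $\sigma=d_b$. In that case \eqref{e2d} gives $w_1=s_1\{S\}_2\int\varrho^3+O(\nu^2)$. By (A3) and Lemma \ref{ref}, for small $\nu$,
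\begin{equation}\label{cstar}
C_M^{-1}\nu^3\Omega\le\mathsf c_*\le C_M\nu^3\Omega .
\end{equation}
Thus the bending produces fibres along $e_2$ with strength about $\mathsf c_*a^2$. The next lemma tells us where to put them.

\begin{lem}\label{resp}
Given $\varepsilon',M'>0$, there are $\alpha_\pm\in C_c^\infty(\{1<|\xi|<2\})$, even in $\xi_1$ and odd in $\xi_2$, such that
$$\Big|e^{2s}\int\alpha_\pm^2(\xi)\,k_*(\mathsf D_s\xi)\,d\xi\mp g(s)\Big|\le\varepsilon'e^{2s}\qquad\text{for all }s\le M'.$$
\end{lem}

\begin{proof}
Let $\alpha^2$ be a radial bump of unit mass for $dr/r$, multiplied by a function $\mathsf w$ of $\phi=\log|\tan\psi|$. The form $|x|^2k_*(x)\,d\psi$ transforms covariantly under linear area-preserving maps, and $\sin4\psi=2\sech'\phi$ in the first quadrant. So the integral equals
$$\frac1{2\pi}\int_{\mathbb R}\mathsf w(\phi)\sech''(\phi+2s)\,d\phi .$$
Cut off $\pm e^{-2s}g(s)$ beyond $s=M'$. It can then be approximated uniformly by functions whose Fourier transforms lie in $C_c^\infty(\mathbb R\setminus\{0\})$. The Fourier transform of $\sech$ has no zeros. So each such function is given by the above formula with a Schwartz function $\mathsf w$, which we may approximate by one in $C_c^\infty$.

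Adding a constant to $\mathsf w$ does not change the integral, so we may assume $\mathsf w>0$. Finally, multiply $\sqrt{\mathsf w}$ by a smooth odd function of $\xi_2/|\xi|$ that equals $\pm1$ outside a thin neighbourhood of $0$. The resulting change is arbitrarily small, uniformly for $s\le M'$.
\end{proof}

We apply Lemma \ref{resp} with $M'=3M+1$ and $\varepsilon'=\varepsilon/C_M$, and we put $\varpi=e^{-3M}/4$. For $0\le j<I/\epsilon$ let $z_j=N+\epsilon j$, and let $i$ be the block containing $z_j$. Define
\begin{equation}\label{defa}
a=\sum_ja_j,\qquad a_j(\xi)=\Big(\frac{\epsilon|\lambda_i|e^{-2d_i}}{\mathsf c_*}\Big)^{1/2}\alpha_{\operatorname{sgn}\lambda_i}\big(\varpi^{-j}\mathsf D_{d_i}\xi\big).
\end{equation}
The \emph{cells} $\operatorname{supp}a_j$ lie in disjoint nested annuli. Define the depth of a point by $z(x)=N+\epsilon\log|x|/\log\varpi$. Define $d(z,t)$ for all $t\ge0$ by $d(z,0)=L$ and by letting $d_t(z,t)$ be the value of $\partial_2v_2$ at depth $z$ on the $x_2$-axis.

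We extend $W$ to early times. With $\omega(z)=(\lambda/\Omega)2^{z-\bar z}2^{-3c\bar z}$, we have
$$W=\Omega\,\omega\,2^{(1+3c)\Theta}\quad\text{for }t\ge t_+ .$$
For $t<t_+$ we put
$$W=\nu^{-1}\omega\,\bar m^2e^{-3D},\qquad\Theta=0,\qquad\Xi=\bar z .$$
Regarding $W$ as a function of $x$, define
$$[f]_W=\sup_{|x-x'|\le|x|/2}\frac{|f(x)-f(x')|}{W(x)\,(|x-x'|/|x|)^\beta}.$$

\begin{lem}\label{cz}
Let $0<\beta\le\frac12$ and $W(x')\le W(x)\,r(x,x')^{\beta/2}$, where $r(x,x')$ is the larger of $|x|/|x'|$ and $|x'|/|x|$. If $f$ decays like a power at infinity, then $[\mathcal Tf]_W\le C(\beta)[f]_W$. If $f$ has compact support, $|f|\le W$ and $[f]_W\le1$, then $\mathcal Tf(x)$ differs by at most $C(\beta)W(x)$ from the integral of the kernel against $f$ over $\{|x'|>|x|\}$.
\end{lem}

\begin{proof}
Chaining over dyadic annuli gives $|f(x')-f(x)|\le C[f]_WW(x)\,r(x,x')^\beta$. Split the plane into the regions $|x'|<|x|/4$, $|x|/4\le|x'|\le4|x|$ and $|x'|>4|x|$, and subtract the constant $f(x)$ for the first assertion. In the first region the bound is integrable. In the second we use the Schauder estimate. In the third, moving the point of evaluation changes the kernel by $O(|x||x'|^{-3})$, and the bound is again integrable.
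\end{proof}

\subsection{Estimates}

Problem \eqref{hom} is an ordinary differential equation in Lagrangian variables. It is locally solvable in the weighted H\"older spaces of Step 4 below, and the estimates of that step allow us to continue the solution. We assume (B1)--(B4) for $t\ge t_+$, together with the bootstrap bound
\begin{equation}\label{boot}
[E(t)]_W\le K\epsilon .
\end{equation}
We shall improve \eqref{boot} by a factor of two and then derive \eqref{casc}. A unit interval of depths contains $O(1/\epsilon)$ dyadic annuli, and $W$ decays exponentially on both sides of its maximum. So \eqref{boot} implies $|E|\le CK\sup_zW$.

\medskip\noindent\emph{Step 1: trajectories.}
Fix $t$, a point $x$ of depth $z$, and a point $x'$ with $\delta:=|x-x'|/|x|\le\frac12$. Follow both trajectories backward in time. For a quantity $f$ attached to a trajectory, put $\|f\|=|f|+|f-f'|\delta^{-\beta}$, where $f'$ is its value on the second trajectory. Put
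$$\mathsf k(s)=1+\Theta(z,t)-\Theta(z,s)+D(s)-D(t).$$
We take $\beta$ so small that $C_M\beta<c/10$ for all the constants $C_M$ that appear in exponents. By (B1) and $\int\bar m^2\le C\nu$,
\begin{equation}\label{intW}
\int_0^tW(z,s)\,e^{2(D(s)-D(t))}e^{C_M\beta\mathsf k(s)}ds\le
\begin{cases}C\omega(z)e^{-3D(t)},&t\le t_+,\\C,&t\ge t_+.\end{cases}
\end{equation}
By (A3) and (B2) we also have
\begin{equation}\label{time}
s-t_+\le C_M(1+\Theta(z,s))/\Omega\qquad\text{for }s\ge t_+ .
\end{equation}

The off-diagonal entries of $E$ vanish on the axes. Hence at any depth $z'$, $\nabla v$ differs from $d_t(z,s)\diag(-1,1)$ by at most $CK(\epsilon+|z-z'|)$ times the maximum of $W$ between $z$ and $z'$. The variation of $d(z,\cdot)$ on $[s,t]$ is at most $C_M\mathsf k(s)$. A continuity argument backward in $s$, using \eqref{intW}, now gives two bounds. The depth of either trajectory at time $s$ is $z+O(C_M\epsilon\mathsf k(s))$, and their relative distance is at most $\delta e^{C_M\mathsf k(s)}$. Therefore
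\begin{equation}\label{grad}
\big\|\nabla v(X(s),s)-d_t(z,s)\diag(-1,1)\big\|\le CK\epsilon\,W(z,s)\,e^{C_M\beta\mathsf k(s)}.
\end{equation}
The same bound holds for $\diag(v_1/x_1,v_2/x_2)$, since $v_1/x_1=\int_0^1\partial_1v_1(rx_1,x_2)\,dr$, and likewise for $v_2$. Integrating these bounds and \eqref{stg}, we obtain at time $t$
\begin{equation}\label{coord}
x=\diag(e^{\iota_1},e^{\iota_2})\,\mathsf D_{d(z,t)}\xi,\qquad\|\iota_1\|+\|\iota_2\|+\|\sigma-d(z,t)\|+\|\vartheta\|\le CK\epsilon .
\end{equation}
We take $\epsilon$ so small that the right-hand side is much less than $1$.

Suppose that one of the two labels lies in the cell $j$. From \eqref{coord} we get $|z-z_j|\le C\epsilon(1+|d(z,t)-d_i|)$. With (B2) this gives
\begin{equation}\label{cell}
|z-z_j|\le C\epsilon(1+\Xi+D),\qquad|d(z,t)-d_i|\le C_M(1+\Xi+D).
\end{equation}
The normalized labels $\varpi^{-j}\mathsf D_{d_i}\xi$ of the two points differ by at most $C\delta^\beta+C\delta e^{2|d(z,t)-d_i|}$. So $\|a_j\|$ is at most $Ce^{C_M\beta(\Xi+D)}$ times the amplitude in \eqref{defa}. By \eqref{cstar} and $\lambda\le\Omega$,
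\begin{equation}\label{abound}
\|a\|^2\le C\nu^{-3}\,\omega(z)\,2^{-c\bar z}\,e^{C_M\beta(\bar z+D)} .
\end{equation}

\medskip\noindent\emph{Step 2: the reduced stress after $t_+$.}
Let $t\ge t_+$ and put $\mathcal Z=\omega(z)e^{C_M\beta\Theta(z,t)}$. On $[t_+,t]$, (B2) shows that $\varrho$ is comparable to $2^{-(1+4c)\Theta}$. From \eqref{stg}, \eqref{time} and \eqref{grad} we get, for $s\le t$,
\begin{gather*}
\|\gamma(s)\|\le CK\epsilon\mathcal Z,\\
\|\vartheta(s)\|+\|\sigma(s)-d(z,s)\|\le CK\epsilon\mathcal Z\,(1+\Theta(z,s))\,2^{(1+3c)\Theta(z,s)} .
\end{gather*}
By \eqref{e2d} and \eqref{time},
$$\int_{t_a}^t\sup S\cdot\varrho\,(1+\Theta)2^{(1+3c)\Theta}ds\le C\nu .$$
The right-hand sides of \eqref{red} have the form $S\varrho$ times smooth functions that vanish when $b=\gamma=\vartheta=a=0$. Gronwall's inequality therefore gives
\begin{equation}\label{west}
\|w_1\|\le C\nu,\qquad\|w-aw_1\|+\|\mathsf p-1\|\le CK\epsilon\mathcal Z+C\|a\|^2 .
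\end{equation}
With $\mathsf v=(\vartheta,1)$, the reduced stress is
$$\tau^r=\langle S\mathsf p^2\rangle\varrho\,e_1\otimes e_1+\langle S\mathsf pw\rangle(e_1\otimes\mathsf v+\mathsf v\otimes e_1)+\langle Sw^2\rangle e^{2\sigma}\,\mathsf v\otimes\mathsf v .$$
Its main part is
$$\tau^m=\mathsf c\,a^2e^{2\sigma}\,\mathsf v\otimes\mathsf v .$$
By \eqref{cstar} and \eqref{west}, $\|\mathsf c\|\le C\mathsf c_*$. So \eqref{defa}, \eqref{coord}, \eqref{cell} and (B2) give
\begin{equation}\label{main}
\|\tau^m\|\le C\epsilon\lambda2^z2^{-(1+4c)\Xi}e^{C_M\beta\Xi}\le C\epsilon\,W\,2^{-c\Xi/2}.
\end{equation}
Since $\langle Sw_1\rangle=0$, the H\"older quotients of the first two terms of $\tau^r$ are at most
$$C\nu\Omega(K\epsilon\mathcal Z+\|a\|^2)\le(C\nu K\epsilon+o(1))W .$$
The third term differs from $\tau^m$, in the norm $\|\cdot\|$, by at most
$$C\Omega(\|a\|+\mathcal Z)\mathcal Z\,2^{(1+4c)\Theta}\le CW(\|a\|+\mathcal Z)\,2^{c\bar z}e^{C_M\beta\bar z}=o(1)W .$$
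Here we used \eqref{abound}, $\omega\le2^{-3c\bar z}$ and $\bar z\ge N$. Thus
\begin{equation}\label{err1}
[\tau^r-\tau^m]_W\le C\nu K\epsilon+o(1)\qquad(t\ge t_+).
\end{equation}

\medskip\noindent\emph{Step 3: comparison of the two laminates.}
For $t\le t_b$ we apply Lemma \ref{ana} to the reference solution, with $t_0=0$. The parameter $a$ enters only through $\phi_2(0)$, so $\delta_0\le C_0e^{-2L}|a|$. By (A1) and \eqref{intW},
\begin{equation}\label{Nb}
\mathcal N\le C_0\Omega^{10/q}e^{-2D(t)}|a|+CKe^{-3D(t)}=o(1).
\end{equation}
In particular $|F_5|\le C_0\bar m$ up to $t_b$, and the perturbation of the state at $t_a$ is at most $\Omega_a^{-1}$.

Now express the levels $1$ and $2$ of the five-level laminate in the label $\xi$. Put $\mathsf f=F_2e_1$ in this label, and write
$$F_5=\mathsf f\otimes e^LK_1+\mathcal E\qquad(t\ge t_a).$$
The length of $F_{i-1}f_i$ has logarithmic derivative $\mathbf t_i\cdot A_{i-1}\mathbf t_i$. So at time $t_a$, Lemmas \ref{ana} and \ref{ref} give
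$$|\mathsf f|\le C\Omega_a^{-1},\qquad|F_3f_4|\ge e^\Lambda/4,\qquad|\mathcal E|\le C\sqrt\Omega\,\Omega_a^{-2}.$$
When $t_+=0$ we have instead $|\mathsf f|=|F_3f_4|=|\mathcal E|=1$, and the bounds below are unchanged. Also, \eqref{lam} and $e^{\sigma}\ge\Omega_a/C$ on $[0,t_a]$ give $|b_1|+|b_2|\le C\Omega_a^{-2}$ at $t_a$.

Put $\tilde\sigma=-d_b$ before $t_+$ and $\tilde\sigma=\sigma$ after $t_+$. We argue as long as $\int_{t_a}^t\sup_\theta|F_5|^2\le1$ and $|b_1|+|b_2|\le1$ along the trajectory. By (A2), (B3) and \eqref{grad}, a vector transported by any $A_i$ changes its length between times $s$ and $t$ by a factor at most $Ce^{\tilde\sigma(t)-\tilde\sigma(s)}$. Hence
$$|\mathsf f|\le Ce^{\tilde\sigma},\qquad|F_3f_4|^{-1}\le C\Omega_a^2e^{\tilde\sigma}.$$
The remainder satisfies
$$\dot{\mathcal E}=A_5\mathcal E+(A_5-A_2)\mathsf f\otimes e^LK_1 .$$
We have $\mathbf n_3\cdot\mathsf f=0$, $|\mathbf n_4\cdot\mathsf f|=e^{-L}\ell^{-2}/|F_3f_4|$ and $|\mathsf s_5|=|b_5|\le1$. So the forcing is at most $C(\Omega_a^2|\mathsf s_4|+\sqrt\Omega)e^{\tilde\sigma}$. Since $t-t_a\le C\Omega_a^2/\Omega$, we obtain
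$$|\mathcal E|\le C\sqrt\Omega\,\Omega_a^{-1}e^{\tilde\sigma},\qquad|\tau_2-S\,\mathsf f\otimes\mathsf f|\le C\Omega\,\Omega_a^{-1}e^{2\tilde\sigma}.$$
Therefore $(b_1,b_2)$ satisfies \eqref{red} with an error at most $C\Omega\Omega_a^{-1}e^{2\tilde\sigma-2\sigma}$. By \eqref{e2d} and \eqref{time}, the integral of this error is at most $C\Omega_a^{-1}\log\Omega$. By Gronwall's inequality, $(b_1,b_2)$ differs from the reduced solution by at most $\Omega_a^{-1/2}$. It follows that
\begin{equation}\label{comp}
|\tau-\tau^r|\le C\Omega\,\Omega_a^{-1/2}e^{2\sigma}\qquad(t\ge t_a).
\end{equation}
We have $2^{4c\Theta}\Omega/\lambda\le\Omega^{C_0/q}$. Using this with \eqref{west} and \eqref{main}, we also get
\begin{equation}\label{sup}
|F_5|^2\le
\begin{cases}
C\nu\Omega e^{-2d_b},&t_a\le t\le t_+,\\
C\nu\Omega\varrho+C\epsilon W+\Omega_a^{-1/2}\lambda2^\Theta,&t\ge t_+.
\end{cases}
\end{equation}
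The integral of the right-hand side along the trajectory is at most $C(\nu+\epsilon)+o(1)$. This closes the continuity argument. The same proof gives \eqref{sup} for the reference solution with any $\chi\in[0,1]$.

\medskip\noindent\emph{Step 4: rough bounds.}
By (A1), (B1), (B4), \eqref{grad} and \eqref{sup},
\begin{equation}\label{logO}
\int_0^t\Big(\sup_x|\nabla v|+\sup_{x,\theta}|F_5|^2\Big)ds\le C_M\log\Omega .
\end{equation}
The constant does not depend on $\beta$. Indeed, the terms that involve $\beta$ carry a factor $K\epsilon$, $\nu$ or $o(1)$.

Let $[\cdot]_*$ be the seminorm of Lemma \ref{cz} with exponent $\frac12$ and weight
$$\omega_*(x)=\min\big\{1,\ |x|^{-1/4},\ (|x|\varpi^{-I/\epsilon})^{1/4}\big\}.$$
Let $y(t)$ be this seminorm of the state, with $F_5$ divided by its global supremum. Then $y(0)\le\Omega^{C_M}$, and Lemma \ref{cz} gives $[E]_*\le C_0\sup|F_5|^2y$. By \eqref{state}, $\dot y$ is at most $C_0y$ times the integrand of \eqref{logO}. So $y\le\Omega^{C_M}$. The same argument applies to the reduced laminate. Hence $[\tau-\tau^r]_*\le\Omega^{C_M}$.

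Put $\mathsf d=\dist(z,[N,N+I])$. For $t\ge t_b$, the definition of $W$ gives
$$W\ge\Omega^{1-0.0007-C_0/q}\,e^{2\sigma}\,2^{-\mathsf d}.$$
So \eqref{comp} yields $|\tau-\tau^r|\le\Omega^{-0.004}\,2^{\mathsf d}\,W$. On the other hand $\omega_*\le2^{-\mathsf d/(4\epsilon)}$. We take the geometric mean of the two bounds on the difference of $\tau-\tau^r$ at $x$ and $x'$, with weights $1-2\beta$ and $2\beta$. For $C_M\beta\le10^{-3}$ and $\epsilon\le\beta/2$ this gives
\begin{equation}\label{err2}
[\tau-\tau^r]_W=o(1)\qquad(t\ge t_b).
\end{equation}

We can also differentiate \eqref{hom} and \eqref{state} in $x$ and $\theta$. The highest derivatives obey the same linear inequality, forced by products of derivatives that are already estimated. By \eqref{logO} and induction, for $k\le20$,
\begin{equation}\label{rough}
(1+|x|)^{k+1/4}|\nabla^k(E,p')|+|\nabla_{y,\theta}^kb_i|\le\Omega^{C'} ,
\end{equation}
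where $C'$ depends on all the fixed parameters.

\medskip\noindent\emph{Step 5: improvement of \eqref{boot}.}
Let $t\le t_+$. Put $\tau^\circ=\tau$ for $t\le t_b$, and $\tau^\circ=\tau^r$ afterwards. In the second case we apply Lemma \ref{ana} to the reduced laminate with $t_0=t_a$. By \eqref{stg}, its initial state depends holomorphically on $(E,a)$, and
$$\delta_0\le Ce^{-2d_b(t_a)}|a|+C\int_0^{t_a}e^{2(D(s)-D(t_a))}|E|\,ds .$$
So by (A2), \eqref{Nb} holds in this case with a constant $C$ in place of $C_0\Omega^{10/q}$.

In both cases $\tau^\circ(t)$ is a holomorphic function of $(E,a)$, bounded by $C\bar m^2$ on the set where $\mathcal N\le1/C_0$. It is even in $a$. For $t\le t_b$ we have $\Omega^{20/q}e^{-4D}\le e^{-3.5D}$. Let $E(s)$ and $E'(s)$ be the values of $E$ on the two trajectories. Cauchy's estimates in $(E,a^2)$ give
$$|\tau^\circ(x)-\tau^\circ(x')|\le C\bar m^2\Big(\int_0^te^{2(D(s)-D(t))}|E-E'|\,ds+e^{-3.5D(t)}|a^2-a'^2|\Big).$$
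By \eqref{intW}, \eqref{grad} and \eqref{abound}, $[\tau^\circ]_W\le C\nu K\epsilon+o(1)$.

Put $\tau^m=0$ for $t<t_+$. Combining this with \eqref{main}, \eqref{err1} and \eqref{err2}, we have at all times
\begin{equation}\label{split}
[\tau^m]_W\le C\epsilon,\qquad[\tau-\tau^m]_W\le C\nu K\epsilon+o(1).
\end{equation}
By Lemma \ref{cz}, $[E]_W\le C\epsilon+C\nu K\epsilon+o(1)$. We take $K=4C$, then $\nu$ small, and then $J_0$ small and $N_0,\Omega_0$ large. This gives $[E]_W\le K\epsilon/2$. The weight $W$ has jumps only at $t_-$ and $t_+$. The first is upward, and just before $t_+$ the bound is $C\nu K\epsilon+o(1)$. So the continuity argument passes both. Hence \eqref{boot} holds as long as (B1)--(B4) do, and this defines $T^\sharp$.

\medskip\noindent\emph{Step 6: the cascade equation.}
By \eqref{boot}, the variation of $d(z,\cdot)-d_b$ on $[0,t_+]$ is at most $CK2^{-3cN}$, and on $[0,t_-]$ it is at most $CKe^{-3D(t_-)}$.

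Let $t\ge t_+$ and $z'<z$, and put $\bar W=\sup_{[z',z]}W$. Note that $\int_{z'}^zW\le C_M\bar W$. By \eqref{split}, Lemma \ref{cz} and summation over dyadic annuli, $\tau-\tau^m$ contributes at most $(C\nu K+o(1))\bar W$ to $d_t(z,t)-d_t(z',t)$. By \eqref{main} and Lemma \ref{cz}, the contribution of $\tau^m$ is, up to $C\epsilon\bar W$, the integral of the kernel against $\tau^m$ between the depths $z'$ and $z$.

We evaluate this integral cell by cell. The integral of $\alpha_\pm^2|\mathsf D_s\xi|^{-2}$ is bounded uniformly in $s$. So by \eqref{main}, the cell $j$ contributes at most $C\epsilon W(z_j)2^{-c\Xi(z_j)/2}$. By \eqref{cell}, at most $C(1+\Xi)$ cells meet the circle of a given depth or lie on the wrong side of it. Their total contribution is at most $C\epsilon\bar W$.

Next we compare $\mathsf c$ with $\mathsf c_*$. For fixed $k$ we have $\sigma-d_b=o(1)$ while $n\le k$. The times with $n\ge k$ contribute $O(2^{-k})$ to $\int S\varrho$, and the same holds with $e^{-2d_b}$ in place of $\varrho$. So $\mathsf c/\mathsf c_*=1+o(1)$ if $n\ge N/2$. If $n\le N/2$, then the factor $2^{-c\Xi/2}$ is $o(1)$.

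On the cell $j$, \eqref{coord} holds with $z_j$ in place of $z$. This follows from \eqref{cell}, \eqref{boot} and (B1). The errors in \eqref{coord} change the integrand by at most $CK\epsilon|x|^{-2}|\tau^m|$. Hence, by \eqref{defa} and Lemma \ref{resp}, the cell $j$ contributes
$$\epsilon\lambda_i\,g(d(z_j,t)-d_i)+O\big((C_M\varepsilon'+CK\epsilon+o(1))\,\epsilon W(z_j)\big).$$
Finally, $g(d(z_j,t)-d_i)$ vanishes unless $\Xi\le C_M$, and $d(\cdot,t)$ varies by at most $CK\epsilon$ over an interval of length $\epsilon$. So the sum over $j$ differs from $\int_{z'}^z\mathcal G$ by at most $(C_M\varepsilon'+CK\epsilon+o(1))\bar W$. With our choice of parameters, this proves \eqref{casc}.

\section{Proof of Proposition \ref{pro}}\label{sec4}

It remains to turn the homogenized solution on $[0,T']$ into an exact one. From now on $C$ may depend on all the fixed parameters and on $V$. Put
$$\mathcal M=\mathcal K\,\Omega^{C}\exp\Big(C\int\mathfrak m\Big),\qquad R=\mathcal M^{C_2},$$
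where $C_2$ is a large absolute constant. We call a quantity \emph{negligible} if it is bounded by $\mathcal M^{C_0}R^{-1/4}$. The derivatives in \eqref{rough} are at most $\mathcal M$. The time derivatives that we need are at most $\mathcal M^{C_0}$, by the equations.

\subsection{Localization}

Let $\chi_0$ be an even cut-off function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The map $F_b^{-1}X$ is the flow of a field $\nabla^\perp\psi$ with $\psi(0)=0$ and $|\nabla^2\psi|\le\mathcal M^{C_0}(1+|y|)^{-1/4}$. Let $\Phi_0$ be the flow of $\nabla^\perp(\chi_0(4|y|/R)\psi)$. It equals $F_b^{-1}X$ for $|y|\le R/8$. Elsewhere, $\nabla\Phi_0-I$ and its time derivative are negligible.

At each $y$ we solve the five-level laminate equations with
$$F_0=F_b\nabla\Phi_0,\qquad a=a(\xi),\qquad\chi=\chi_0(y_1/R)\,\chi_0(y_2/R^2).$$
By \eqref{logO} and \eqref{sup}, this solution depends on its data with polynomial bounds. So it is negligibly close to the homogenized solution for $|y|\le R$. For $|y|\ge R$ it is the reference solution with amplitude $\chi$, whose mean stress $\tau^\chi$ is diagonal. We take
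$$p_0=p(0,t)+\tau^\chi_{11}-e^{2\Lambda}+\chi_0(4|y|/R)\,p'(X,t),$$
where $p$ is the pressure of the given solution.

Let $\mathcal P^\chi$ be the value of $\mathcal P_0$ for the reference solution, with the last term of $p_0$ omitted. It is diagonal, its first entry does not depend on $\chi$, and it equals $\mathcal P(0,t)$ where $\chi=0$. Hence $\div\mathcal P^\chi=(0,\partial_2\mathcal P^\chi_{22})$. This is at most $\mathcal M^{C_0}R^{-2}$ on a set of area $O(R^3)$, so its $L^2$ norm is negligible.

The Piola stress of the homogenized solution is divergence free. So it has the form $\mathcal P^1+\nabla^\perp\mathsf r$, row by row, with $|\nabla\mathsf r|\le\mathcal M^{C_0}(1+|y|)^{-1/4}$. Cutting off $\mathsf r$ at radius $R$, we see that $\mathcal P_0-\mathcal P^\chi$ is the sum of two compactly supported tensors, one divergence free and the other negligible.

\subsection{The approximate solution}

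Let $\varphi^\pm(\xi)$ solve
$$\partial_2\varphi^\pm=\pm a\,\partial_1\varphi^\pm,\qquad\varphi^\pm(\xi_1,0)=\xi_1 .$$
By \eqref{defa}, the integral of $|\partial_1a|$ along any characteristic is $o(1)$. So $\partial_1\varphi^\pm\in[\frac12,2]$, and the higher derivatives are at most $\mathcal M$. We substitute $\theta_i=R^i\varphi_i(y)$, where
$$\varphi_1=\varphi_5=y_1,\qquad\varphi_2=e^{-L}\varphi^{s_1}(\xi),\qquad\varphi_3=y_2,\qquad\varphi_4=y_2+\varsigma y_1 .$$
Then $\nabla\varphi_i$ is parallel to $k_i$. The phases $\varphi_2$ and $\varphi_4$ jump where $s_1$ or $s_3$ changes sign. Near these lines nothing depends on the phase that jumps, because $\mathsf m$ vanishes there. So all the functions below are smooth.

Let $\mathcal B_i$ be the periodic function with $\langle\mathcal B_i\rangle_i=0$ and
$$\partial_{\theta_i}^2\mathcal B_i\;\nabla^\perp\varphi_i\otimes\nabla\varphi_i=b_if_i\otimes k_i .$$
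Put $\mathcal H_i=R^{-2i}\mathcal B_i$, regarded as a function of $(y,t)$. The trace-free matrix $\nabla\nabla^\perp\mathcal H_i$ equals $b_if_i\otimes k_i$ up to a negligible error. So its determinant and its square are negligible. The two maps $\mathrm{id}\pm\frac12\nabla^\perp\mathcal H_i$ have the same Jacobian $1+\frac14\det\nabla^2\mathcal H_i$, and they equal the identity outside a compact set. Hence they are diffeomorphisms, and
$$\Phi_i=\big(\mathrm{id}+\tfrac12\nabla^\perp\mathcal H_i\big)\circ\big(\mathrm{id}-\tfrac12\nabla^\perp\mathcal H_i\big)^{-1}$$
preserves area.

These maps move points by at most $\mathcal M^{C_0}R^{-i}$, and to leading order they move them along the level lines of $\varphi_i$. So they change $\theta_1,\dots,\theta_i$ negligibly. It follows that $\nabla\Phi_i=I+b_if_i\otimes k_i$ up to a negligible error. For $\Phi=\Phi_0\circ\Phi_1\circ\dots\circ\Phi_5$, the chain rule shows that $F_b\nabla\Phi-F_5$ and its time derivative are negligible.

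Put $\delta=R^{-20}$ and
$$\tilde\zeta(y,t)=\zeta\big(\delta\,\Phi(y/\delta,t),\,t\big),\qquad\tilde p(y,t)=p(y,t)+p_5(y/\delta,t)-p(0,t).$$
The map $\tilde\zeta$ is symmetric and area preserving, and it equals $\zeta$ for $|y|\ge3\delta R^2$. In the ball $|y|\le3\delta R^2$, the functions $F$, $A$ and $p$ differ negligibly from their values at the origin, and $\tilde\zeta_{tt}-\zeta_{tt}$ is negligible. Let $\tilde{\mathcal P}$ be the stress \eqref{1.3} of $(\tilde\zeta,\tilde p)$. Then $\tilde{\mathcal P}-\mathcal P$ equals $\mathcal P_5-\mathcal P(0,t)$ up to a negligible error.

By \eqref{piola}, $\mathcal P_i-\mathcal P_{i-1}=\partial_{\theta_i}\mathsf r_i\otimes\nabla^\perp\varphi_i$ with $\mathsf r_i$ periodic and of mean zero in $\theta_i$. This differs negligibly from the divergence-free tensor $R^{-i}\nabla^\perp\mathsf r_i$. The $L^2$ norm of $\div\mathcal P^\chi$ is unchanged by the rescaling. Altogether,
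\begin{equation}\label{resid}
\tilde\zeta_{tt}=\div(\tilde{\mathcal P}+\mathcal R)+f,\qquad\|\mathcal R\|_{L^\infty}+\|f\|_{L^\infty_tL^2_y}\ \text{ negligible}.
\end{equation}

We now bound $\tilde A$, $\tilde F$ and $\tilde p$. We use \eqref{boot}, Lemma \ref{ref} and \eqref{sup}, together with (A2) and (B1). These show that $1+|\tilde A|+|\tilde F|^2+|\tilde p|$ is at most
$$\tilde{\mathfrak m}(t)=C_0\mathfrak m(t)+\frac C{(t_+-t)_++\Omega^{-1}}+\frac C{T'-t+\Omega^{-3q}}.$$
This function is nondecreasing. By \eqref{time}, $\int\tilde{\mathfrak m}\le C_0\int\mathfrak m+C\log\Omega$. Furthermore $|\tilde A_t|\le\mathcal M^{C_0}$. The $H^{10}$ norm of the Eulerian initial data is at most $R^{C_0}$, and so are the space-time Lipschitz norms of $\tilde A,\tilde F,\tilde p$.

\subsection{The exact solution}

\begin{lem}\label{stab}
Let $2\le r<\infty$. Let $\zeta'$ be a H\"older solution on $[0,t]$. Let $\tilde\zeta$ be an area-preserving map of the same regularity, with the same initial data, that satisfies the equation in \eqref{resid}. Put
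$$\mathsf w=(\zeta'_t-\tilde\zeta_t)\circ\zeta'^{-1},\qquad Z=(I-\tilde FF'^{-1})\circ\zeta'^{-1}.$$
Suppose that $|Z|\le\frac12$ and $|\zeta'_t|\le V'$. Suppose also that $1$, $|A'|$, $|F'|^2$, $|\tilde A|$ and $|\tilde p|$ are bounded by a nondecreasing function $\tilde{\mathfrak m}$. Then, in $L^r(\mathbb T^2\times[0,t])$,
$$\|\nabla\mathsf w\|+\|Z\|\le C\tilde{\mathfrak m}(t)^2\exp\Big(C\int_0^t\tilde{\mathfrak m}\Big)\big(\|\mathcal R\|_{L^\infty}+\|f\|_{L^\infty_tL^2_y}\big),$$
where $C$ depends only on $r$, $V'$ and the torus.
\end{lem}

\begin{proof}
We work in the Eulerian coordinates of $\zeta'$, whose velocity we denote by $v$. We have
$$\nabla\mathsf w=A'-\tilde A(I-Z),\qquad\div\mathsf w=\tr(\tilde AZ),\qquad(\partial_t+v\cdot\nabla)Z=\nabla\mathsf w-ZA'.$$
Let $\pi$ be the difference of the two pressures at the same label. Since $\tilde F^{-\TT}F'^{\TT}=(I-Z)^{-\TT}$, subtracting the two equations gives
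\begin{equation}\label{weq}
\mathsf w_t+\div(\mathsf w\otimes v)-\div(\nabla\mathsf w+\nabla\mathsf w^{\TT})+\nabla\pi=\div\mathsf G-f,
\end{equation}
where $|\mathsf G|\le C_0\tilde{\mathfrak m}(|Z|+|\mathcal R|)$.

Apply the Leray projection to \eqref{weq}. We use the $L^r$ estimate for the heat operator \cite{LSU}: if $\mathsf u_t-\Delta\mathsf u+k\mathsf u=\div\mathsf G$ with $k\ge1$ and zero data, then $\|\nabla\mathsf u\|+\sqrt k\|\mathsf u\|\le C_r\|\mathsf G\|$. With the weight $e^{-kt}$ and $k=C(1+V'^2)$, the convective term is absorbed. The gradient part of $\mathsf w$ is controlled by $\div\mathsf w$, and $L^2\subset W^{-1,r}$.

Let $g_1(s)$ and $g_2(s)$ be the spatial $L^r$ norms of $\nabla\mathsf w$ and $Z$. We obtain, for every $s\le t$,
$$\int_0^sg_1^r\le C\int_0^s(\tilde{\mathfrak m}g_2)^r+\varepsilon_0^r,\qquad\dot g_2\le g_1+C\tilde{\mathfrak m}g_2 ,$$
where $\varepsilon_0=C\tilde{\mathfrak m}(t)(\|\mathcal R\|_{L^\infty}+\|f\|_{L^\infty_tL^2_y})$. Since the first inequality holds for all $s$, it remains true with any nonincreasing weight bounded by $1$. We use the weight $\tilde{\mathfrak m}^{1-r}e^{-k'\int\tilde{\mathfrak m}}$. By Young's inequality,
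$$\frac d{ds}\big(e^{-k'\int\tilde{\mathfrak m}}g_2^r\big)\le e^{-k'\int\tilde{\mathfrak m}}\big(\tilde{\mathfrak m}^{1-r}g_1^r+(C-k')\tilde{\mathfrak m}g_2^r\big).$$
Integrating, with $k'$ large, we get $g_2\le\varepsilon_0e^{C\int\tilde{\mathfrak m}}$. The bound on $g_1$ follows.
\end{proof}

With $\mathcal R=f=0$ the proof works in any dimension, and it gives the uniqueness asserted in Theorems \ref{thm1} and \ref{thm2}.

Let $\zeta'$ be the smooth solution with the same initial data as $\tilde\zeta$. It is symmetric. The standard commutator estimates give
$$\frac d{dt}\|(v,U)\|_{H^{10}}^2\le C\big(1+\|\nabla v\|_{L^\infty}+\|U\|_{L^\infty}^2\big)\|(v,U)\|_{H^{10}}^2 .$$
Here the terms $\|U\|_{L^\infty}\|\nabla v\|_{H^{10}}\|(v,U)\|_{H^{10}}$ are absorbed by the viscosity.

We argue as long as $|\nabla\mathsf w|+|Z|\le R^{-1/20}$. Then Lemma \ref{stab} applies, with a fixed multiple of $\tilde{\mathfrak m}$, and $\|(v,U)\|_{H^{10}}\le R^{C_0}$. So $\nabla\mathsf w$ and $Z$ have space-time Lipschitz norms at most $R^{C_0}$, and their $L^r$ norms are at most $R^{-1/5}$. They vanish at $t=0$. Interpolation gives
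$$|\nabla\mathsf w|+|Z|\le CR^{-\frac r{5(r+3)}}R^{\frac{3C_0}{r+3}}\le R^{-1/10}$$
for a sufficiently large absolute $r$. Hence $\zeta'$ exists on $[0,T']$ and satisfies this bound.

For the pressure, take the divergence of \eqref{weq} and use
$$(\partial_t+v\cdot\nabla)\div\mathsf w=\tr\big(\tilde A_tZ+\tilde A(\nabla\mathsf w-ZA')\big).$$
After normalizing $\pi$ to have mean zero, we get $\|\pi(t)\|_{L^r}\le\mathcal M^{C_0}R^{-1/10}$. Interpolating with the Lipschitz bound gives $|\pi|\le1$.

We can now read off the conclusions of Proposition \ref{pro}. At $y=0$ all the amplitudes $b_i$ vanish. So the path of $\zeta'$ differs from $L-d(\infty,\cdot)$ by at most $\mathcal M^{C_0}R^{-1/10}$ in $C^1$. With the first lines of Step 6, this proves (1). Assertion (2) holds with $\mathfrak m'=C_0\tilde{\mathfrak m}$ and $\mathcal K'=R^{C_0}$.

The first claim in (3) is clear from the construction. For the second, we have $D\ge\frac13\log\Omega-B-1$ on $[0,t]$. So $|E|\le CK\sup_zW\le C(B)\Omega^{-1/2}$ there. The system \eqref{lam} has bounded coefficients on $[0,t]$, and $b=0$ is an equilibrium of it. By Lemma \ref{ref}, its initial data are $O(\Omega^{-1/(2q^2)})$. Gronwall's inequality gives the same bound for all $b_i$ and $\dot b_i$, and (3) follows. This completes the proof of Proposition \ref{pro}. \hfill$\Box$

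\end{document}
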